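\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\l{\lambda}
\def\g{\gamma}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{question}{Question}[section]


\begin{document}

\title[Group identities and nonmatrix varieties]{Group identities, rational identities\\ and nonmatrix varieties of rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Amitsur, a division ring with infinite centre is commutative if its multiplicative group satisfies a nontrivial identity. We remove the restriction on the centre from this theorem and from the Amitsur--Cohn specialization lemma. We then prove that the adjoint group of a Jacobson radical ring satisfies a nontrivial identity if and only if the ring satisfies a nonmatrix identity $[x,y]^m=0$. It follows that semilocal rings, and algebraic algebras over any field, are $PI$-rings whenever their units satisfy a nontrivial group identity.
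\end{abstract}

\maketitle

\section{Introduction}

An associative ring $R$ is called {\em radical} if it is a group under the operation $x+y+xy$. This is the {\em adjoint group} $R^\circ$, which we write as $1+R$. Nilpotency of $R^\circ$, the Engel condition, solvability and semigroup identities are each known to force a polynomial identity on $R$ \cite{Je,AS1,AS2,RW}. Whether an arbitrary group identity does so is the analogue for radical rings of Hartley's problem on torsion group algebras, which was solved in \cite{GSV,Liu1}.

For arbitrary identities, the closest results depend on an infinite supply of central scalars.
\begin{enumerate}
\item Amitsur \cite{Am} proved that a division ring $D$ with infinite centre is commutative if $D^*$ satisfies a nontrivial identity.
\item This rests on his theorem on rational identities. Its matrix form, Cohn's {\em specialization lemma} (Theorem \ref{AC} below), also assumes an infinite centre.
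\item Billig, Riley and Tasi\'c \cite{BRT} proved that the units of a nil-generated algebra over an infinite field satisfy a group identity exactly when the algebra lies in a {\em nonmatrix} variety, that is, a variety omitting the $2\times2$ matrices.
\item Liu \cite{Liu2} showed that an algebraic algebra whose units satisfy a group identity is locally finite, and that it is a $PI$-algebra if the field is infinite.
\end{enumerate}
The question whether the centre may be finite in (1) and (2) goes back to \cite{Am} and \cite[\S6.2]{Co}. To my knowledge it has remained open, as have the general question on radical rings and the case of a finite field in (4).

In this paper we answer all these questions affirmatively (Theorems \ref{spec}, \ref{main}, \ref{units} and Corollary \ref{div}).

The form of Theorem \ref{main} follows Shestakov and Bittencourt \cite{SB}, who extended the characterization of nonmatrix varieties in \cite{MPR} to nonassociative algebras; see \cite{MY} for a version over commutative rings. They control an algebra through its adjoint Jordan algebra, show that the prime members of the variety without nil ideals are commutative because $2\times2$ matrices are excluded, and then read off the identity $[x,y]^m=0$ from generic elements. We pass from prime rings to this identity in a similar way.

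In \cite{SB} the ground field is infinite, so a variety is closed under adjoining a central variable. Our main tool is Theorem \ref{hit}: in any infinite division ring, finitely many elements, not necessarily central, can do the work of a central variable. Its proof uses truncated polynomial rings. Their use for linearization in characteristic $p$ is familiar from Zelmanov's work \cite{Ze}, and the linear change of variables in them comes from Carlson's rank varieties \cite{Ca}.

\section{Division rings}

In this section $D$ is a division ring with centre $C$, and $K=D(t)$ is the division ring of fractions of $D[t]$, where $t$ is central. Finitely many elements of $K$ have a common left denominator in $D[t]$. The centre of $K$ is $C(t)$ \cite[\S2.1]{Co}.

Matrices act on columns, which form right vector spaces. For $s\in D$, the matrix $sT$ is obtained by multiplying the entries of $T$ by $s$ on the left. Rank does not change when the division ring is extended.

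Let $D_C\langle X\rangle$ be the ring freely generated over $D$ by variables $X$ that commute with $C$. An $n\times n$ matrix over a ring is {\em full} if it is not a product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. We will use the following known result.

\begin{thm}[Amitsur, Cohn; see {\cite[\S6.2]{Co}}]\label{AC}
Let $\Delta$ be a division ring whose centre $Z$ is infinite, and let $[\Delta:Z]=\infty$. Then every full matrix over $\Delta_Z\langle X\rangle$ becomes invertible for some values of the variables in $\Delta$.
\end{thm}

We begin with the standard lemma that handles an infinite centre.

\begin{lem}\label{central}
Let $T\in M_n(D[t])$ have degree at most $e$ and be invertible over $K$. Then $T(\l)$ is singular for at most $ne$ elements $\l\in C$.
\end{lem}
\begin{proof}
Put $V=D[t]^n/T\,D[t]^n$. For every $r$, the map $T$ sends the columns of degree less than $r$ injectively to columns of degree less than $r+e$. Hence $\dim_DV\le ne$.

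If $T(\l)$ is singular, then $V/V(t-\l)\cong D^n/T(\l)D^n\ne0$. So $\l$ is an eigenvalue of the $D$-linear operator $t$ on $V$. Eigenvectors with distinct central eigenvalues are linearly independent, and the lemma follows.
\end{proof}

Now let $D$ have characteristic $p>0$. Consider the algebra
\[
E_N=\F_p[e_1,\dots,e_N]/(e_1^p,\dots,e_N^p).
\]
It has the basis of monomials $e^\g$, where $\g\in\Gamma=\{0,\dots,p-1\}^N$. Let $\e_i$ be the matrix of multiplication by $e_i$ in this basis.

\begin{lem}\label{average}
Let $M_i=\sum_{k=0}^dM_{ik}t^k$ for $1\le i\le N$, where $M_{ik}\in M_n(D)$. For $c=(c_{ik})\in\F_p^{N(d+1)}$ put $M(c)=\sum c_{ik}M_{ik}$. Then
\[
\frac1{p^{N(d+1)}}\sum_c\rk M(c)\ \ge\ \frac1{p^N}\,\rk\Big(\sum_iM_i\otimes\e_i\Big),
\]
where the last rank is taken over $K$.
\end{lem}
\begin{proof}
Let $\Phi$ be the operator $f(c)\mapsto M(c)f(c)$ on the right $D$-space of all functions $f\colon\F_p^{N(d+1)}\to D^n$. Then $\rk\Phi=\sum_c\rk M(c)$.

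Every such function is uniquely a polynomial in the $c_{ik}$ with exponents less than $p$ and coefficients in $D^n$. Filter the space by total degree. The relation $c_{ik}^p=c_{ik}$ lowers the degree, so the associated graded space is $D^n\otimes E'$, where $E'=\F_p[e_{ik}]/(e_{ik}^p)$. On it $\Phi$ induces the operator $\Psi$ of degree one given by multiplication by $\sum M_{ik}e_{ik}$.

The leading forms of the elements of $\ker\Phi$ lie in $\ker\Psi$, and they span a space of dimension $\dim\ker\Phi$. Therefore $\rk\Phi\ge\rk\Psi$.

We compute $\rk\Psi$ over $K$. In $K\otimes E'$ put
\[
e_i=e_{i0},\qquad f_{ik}=e_{ik}-t^ke_i\quad(1\le k\le d).
\]
These elements are central and have zero $p$-th powers. The monomials in them with exponents less than $p$ span $K\otimes E'$, so they form a basis. Furthermore,
\[
\sum_{i,k}M_{ik}e_{ik}=\sum_iM_ie_i+\sum_{i,\ k\ge1}M_{ik}f_{ik}.
\]
Order the monomials in the $f_{ik}$ by degree. Then $\Psi$ is block triangular with $p^{Nd}$ diagonal blocks, each equal to $\sum M_i\otimes\e_i$. Hence $\rk\Psi\ge p^{Nd}\rk(\sum M_i\otimes\e_i)$.
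\end{proof}

If $z_1,\dots,z_N$ commute, then the matrix $\sum z_i\e_i$ has zero $p$-th power, so its rank is at most $(1-1/p)p^N$. With noncommuting coefficients it can be almost invertible.

\begin{lem}\label{almost}
Let $D$ have characteristic $p$, let $[D:C]=\infty$, and let $\delta>0$. Then there exist $N$ and $z_1,\dots,z_N\in D[t]$ such that
\[
\rk\Big(\sum_iz_i\e_i\Big)\ge(1-\delta)p^N.
\]
\end{lem}
\begin{proof}
Let $\mathbf1_i$ denote the $i$-th unit vector. By \cite{BTK}, the set $\Gamma$ can be partitioned into chains in which each step adds some $\mathbf1_i$, and each of which meets the level $\sum\g_i=\lfloor N(p-1)/2\rfloor$. By the central limit theorem this level has $o(p^N)$ elements. Choose $N$ so that there are at most $\delta p^N$ chains.

Delete the top element of each chain. We obtain a set $\Gamma'$ with $|\Gamma'|\ge(1-\delta)p^N$ and an injection $\varphi\colon\Gamma'\to\Gamma$ that sends each element to its successor. Let $L$ be the square submatrix of $\sum x_i\e_i$ with columns $\Gamma'$ and rows $\varphi(\Gamma')$. We claim that $L$ is full over $K_{C(t)}\langle x_1,\dots,x_N\rangle$.

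Take a space with basis $v_g$, where $g\in(\Z/p\Z)^N$. Define operators $X_i$ on it by
\[
X_iv_g=\l_{i,g}\,v_{g+\mathbf1_i},
\]
where the $\l_{i,g}$ are commuting indeterminates. Substituting $X_i$ for $x_i$ in $L$ gives the map
\[
e^\g\otimes v_{\g+h}\ \longmapsto\sum_{i:\ \g+\mathbf1_i\in\varphi(\Gamma')}\l_{i,\g+h}\ e^{\g+\mathbf1_i}\otimes v_{\g+\mathbf1_i+h}.
\]
It is block diagonal, with one block for each $h\in(\Z/p\Z)^N$. The nonzero entries of one block are distinct indeterminates, and all the positions $(\varphi(\g),\g)$ are occupied. So every block has nonzero determinant.

The field $C(t)$ is infinite, so we may give the $\l_{i,g}$ values in $C(t)$ that keep all these determinants nonzero. Then $L$ becomes invertible under a homomorphism
\[
K_{C(t)}\langle x_1,\dots,x_N\rangle\to M_{p^N}(K).
\]
A matrix that is not full would become singular, so the claim holds.

By Kaplansky's theorem $D$ is not a $PI$-ring. Hence $K$ is infinite dimensional over its centre, and Theorem \ref{AC} applies to $K$. It gives $z_i\in K$ with $L(z_1,\dots,z_N)$ invertible. Multiplying the $z_i$ on the left by a common denominator does not change the rank and puts them in $D[t]$.
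\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{hit}
Let $D$ be an infinite division ring and let $n,e\ge1$. There is a finite set $S\subset D^e$ with the following property. Whenever
\[
T=T_0+T_1t+\dots+T_et^e,\qquad T_j\in M_n(D),
\]
is invertible over $D(t)$, the matrix $T_0+s_1T_1+\dots+s_eT_e$ is invertible for some $(s_1,\dots,s_e)\in S$.
\end{thm}
\begin{proof}
If $C$ is infinite, take the tuples $(\l,\dots,\l^e)$ for $ne+1$ distinct elements $\l\in C$ and apply Lemma \ref{central}.

Let $C$ be finite. Then $D$ has characteristic $p>0$ and $[D:C]=\infty$. Fix a positive $\delta<1/(n+1)$ and take the elements $z_i=\sum_kz_{ik}t^k$ of Lemma \ref{almost}. Put $Z=\sum z_i\e_i$ and $d=e+\max_i\deg z_i$. For $c\in\F_p^{N(d+1)}$ define
\[
u_j(c)=\sum_{i,k}c_{ik}\,z_{i,k-j}\qquad(0\le j\le e),
\]
where coefficients with negative index are zero. Let
\[
S=\{(u_0(c)^{-1}u_1(c),\dots,u_0(c)^{-1}u_e(c))\ :\ u_0(c)\ne0\}.
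\]
This finite set does not depend on $T$.

Apply Lemma \ref{average} to the $1\times1$ matrices $z_i$. It shows that the proportion of $c$ with $u_0(c)=0$ is at most $\delta$.

Next apply it to the matrices $M_i=z_iT$. Here
\[
M(c)=\sum_ju_j(c)T_j,\qquad \sum_iM_i\otimes\e_i=(1\otimes Z)(T\otimes1).
\]
Since $T$ is invertible, the last matrix has rank $n\rk Z$. Thus the average rank of $M(c)$ is at least $n-n\delta$, and the proportion of $c$ with $M(c)$ singular is at most $n\delta$.

As $(n+1)\delta<1$, there is a $c$ for which $u_0(c)\ne0$ and $M(c)$ is invertible. The matrix $u_0(c)^{-1}M(c)$ has the required form.
\end{proof}

Taking $T=A-tI$, we obtain

\begin{cor}
For every square matrix $A$ over an infinite division ring $D$ there is an element $s\in D$ such that $A-sI$ is invertible.
\end{cor}

\begin{thm}\label{spec}
Let $D$ be a division ring of infinite dimension over its centre $C$, which may be finite. Then every full matrix over $D_C\langle X\rangle$ becomes invertible for some values of the variables in $D$.
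\end{thm}
\begin{proof}
Let $M$ be a full matrix. The ring $D_C\langle X\rangle$ is a free ideal ring, so $M$ is invertible over its universal division ring of fractions $U$ \cite[Chapters 4 and 5]{Co}. The field $C$ is central in $U$. Hence there is a natural homomorphism $K_{C(t)}\langle X\rangle\to U(t)$, which shows that $M$ stays full over $K_{C(t)}\langle X\rangle$. By Theorem \ref{AC}, $M(\eta)$ is invertible for some values $\eta_j\in K$.

Apply Higman's linearization, which repeatedly replaces an entry $f+gh$ by the block $\left(\begin{smallmatrix}f&g\\-h&1\end{smallmatrix}\right)$. It yields a matrix
\[
P+\sum_jA_jx_j,
\]
with $P$ over $D$ and the $A_j$ integer matrices, that is invertible at exactly the same points as $M$. Adjoin one more diagonal block, equal to $1$ in $P$ and to $0$ in each $A_j$.

Write $\eta_j=q^{-1}r_j$ with $q,r_j\in D[t]$. Then $T=qP+\sum A_jr_j$ is invertible over $K$. Its coefficients lie in the set
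\[
\Big\{zP+\sum_jA_j\xi_j\ :\ z,\xi_j\in D\Big\},
\]
which is closed under addition and under left multiplication by $D$. By Theorem \ref{hit}, some matrix $zP+\sum A_j\xi_j$ is invertible. Its last diagonal block is $z$, so $z\ne0$. Hence $M$ is invertible at the point $x_j=z^{-1}\xi_j$.
\end{proof}

\section{Radical rings}

A free group of rank two contains free groups of all finite ranks. So it suffices to consider identities $w(g_1,g_2)=1$ in two variables. We fix a nontrivial reduced word $w$ of length $\ell$, and denote by $\mathcal R_w$ the class of radical rings whose adjoint groups satisfy $w=1$. This class is closed under homomorphic images and direct products.

A prime ring is a torsion-free algebra over $k=\Z$ or over $k=\F_p$. When we work with a prime ring, $k$ denotes this ring of scalars. Consider the Magnus expansion
\[
w(1+X,1+Y)=1+\sum_{n\ge1}w_n(X,Y)\in k\langle\!\langle X,Y\rangle\!\rangle,
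\]
where $w_n$ is homogeneous of degree $n$. The Magnus representation is faithful over $\Z$ and over $\F_p$, so some $w_n$ is nonzero.

The argument in the next lemma is standard in the theory of group identities; compare \cite{GSV,Liu1}.

\begin{lem}\label{square}
Let $R\in\mathcal R_w$ be prime. If $b,c,d\in R$ satisfy $b^2=0$ and $cd=0$, then $cbd=0$.
\end{lem}
\begin{proof}
The algebra $k\langle\alpha,\beta\rangle/(\alpha^2,\beta^2)$ has the alternating words as a basis. It contains the infinite abelian groups
\[
P=1+\sum_{i\ge0}k\,\alpha(\beta\alpha)^i,\qquad Q=1+\sum_{i\ge0}k\,\beta(\alpha\beta)^i.
\]
An alternating product of nonidentity elements of $P$ and $Q$ has a leading term of positive degree. So $P$ and $Q$ generate their free product, which contains a free group of rank two. Choose $u,v$ in it with $g=w(u,v)-1\ne0$. Then $g(a,b)=0$ for all $a,b\in R$ with $a^2=b^2=0$.

Multiply $g$ on the left by $\alpha$ or $\alpha\beta$, and on the right by $\beta$ or $\alpha\beta$. This selects the words with prescribed first and last letters. For a suitable choice we get a nonzero polynomial $f$ over $k$, without constant term, such that $f(ab)=0$ for all these $a,b$.

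Let $n$ be the lowest degree occurring in $f$. If $k=\F_p$, then $f(ab)$ is $(ab)^n$ times an invertible element, because $R$ is radical. If $k=\Z$, replace $a$ by its integer multiples and use a Vandermonde determinant. In both cases $(ab)^n=0$.

Now let $cd=0$. For every $r\in R$ the element $drc$ has square zero. Hence $(b\,drc)^n=0$, and so $(cbd\,r)^{n+1}=0$. By Levitzki's lemma \cite[Lemma 1.1]{He}, a prime ring has no nonzero nil right ideal of bounded index. Thus $cbdR=0$, and $cbd=0$.
\end{proof}

\begin{prop}\label{domain}
Every prime ring $R\in\mathcal R_w$ is a domain.
\end{prop}
\begin{proof}
Suppose that $cd=0$ with $c,d\ne0$. Then $dRc$ contains an element $a\ne0$, and $a^2=0$. Choose $r\in R$ with $h=ara\ne0$, and put $u=1+r$, so that $aua=h$. For arbitrary $s_1,s_2,\ldots\in R$ the elements
\[
b_i=u^i\,as_ia\,u^{-i}
\]
have square zero. Starting from $aa=0$ and using Lemma \ref{square} repeatedly, we get
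\[
0=ab_1\cdots b_ja=hs_1hs_2\cdots hs_j\,(au^{-j}a).
\]
Since $R$ is prime, $au^{-j}a=0$ for all $j\ge1$. Consequently
\begin{equation}\label{triang}
b_ib_j=0\quad\text{for }j\le i.
\end{equation}

Let $Z_1\cdots Z_n$, with $Z_i\in\{X,Y\}$, be a monomial that occurs in $w_n$ with a coefficient $\mu\ne0$. By primeness we can choose the $s_i$ so that
\[
b_1\cdots b_n=u\,as_1hs_2\cdots hs_na\,u^{-n}\ne0.
\]
For $J\subseteq\{1,\dots,n\}$, let $x_J$ be the sum of the $b_i$ with $i\in J$ and $Z_i=X$. Let $y_J$ be the sum of those with $i\in J$ and $Z_i=Y$. By \eqref{triang} these elements generate a nilpotent ring, and
\[
0=w(1+x_J,1+y_J)-1=\sum_{\emptyset\ne H\subseteq J}\mu_Hb_H.
\]
Here $b_H$ is the product of the $b_i$, $i\in H$, in increasing order, and $\mu_H$ is the Magnus coefficient of the corresponding product of the $Z_i$. Inclusion and exclusion over $J$ gives $\mu\,b_1\cdots b_n=0$, a contradiction.
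\end{proof}

The following lemma combines Fox's free derivatives with the usual construction of a free subalgebra in a domain that is not Ore.

\begin{lem}\label{ore}
Every domain $R\in\mathcal R_w$ satisfies the right Ore condition.
\end{lem}
\begin{proof}
Suppose that $aR\cap bR=0$ with $a,b\ne0$. Put $x=ba$, $y=b^2a$ and $v=a^2$. The sum $aR+xR+yR$ is direct.

Let the free group $G$ on $g_1,g_2$ act on $R$ by left multiplication by $1+x$ and $1+y$. Denote by $\omega$ the augmentation ideal of $kG$, and by $\mathfrak a$ the annihilator of $v$ in $kG$. Write an element $f\in\mathfrak a$ as
\[
f=\mu+(g_1-1)f_1+(g_2-1)f_2,\qquad\mu\in k,\ f_1,f_2\in kG.
\]
Then $\mu v+x(f_1v)+y(f_2v)=0$, and all three terms must vanish. Thus $\mu=0$ and $f_1,f_2\in\mathfrak a$.

It follows that $\mathfrak a\subseteq\omega\mathfrak a$, so $\mathfrak a\subseteq\omega^n$ for all $n$. But $w-1\in\mathfrak a$. Hence all the $w_n$ are zero, a contradiction.
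\end{proof}

Recall that a subring $R$ of a division ring $D$ is a {\em right order} if every element of $D$ has the form $rq^{-1}$ with $r,q\in R$. We will use the Posner--Rowen theorem \cite[Chapter 1]{Ro}: a prime $PI$-ring has nonzero centre, and its ring of central fractions is simple and finite dimensional over its centre.

\begin{prop}\label{order}
Let $R$ be a right order in a division ring $D$. Suppose that $w(1+x,1+y)=1$ for all $x,y\in R$ different from $-1$. Then $D$ is commutative.
\end{prop}
\begin{proof}
By Wedderburn's theorem we may assume that $D$ is infinite.

We first express the identity by a matrix. Let $w=g_{i_1}^{\sigma_1}\cdots g_{i_\ell}^{\sigma_\ell}$, where $\sigma_j=\pm1$. Take unknowns $v_1,\dots,v_\ell,v',v''$, put $v_0=v_\ell$, and consider the $\ell+2$ equations
\begin{gather*}
v_{j-1}=g_{i_j}v_j\ \text{ if }\sigma_j=1,\qquad g_{i_j}v_{j-1}=v_j\ \text{ if }\sigma_j=-1,\\
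g_1v'=0,\qquad g_2v''=0.
\end{gather*}
For $g_1=1+x$ and $g_2=1+y$, the matrix of this system has the form
\[
W(x,y)=A_0+A_1x+A_2y
\]
with integer matrices $A_i$. Over any division ring, $W(x,y)$ is singular exactly when $1+x=0$, or $1+y=0$, or $w(1+x,1+y)=1$. In particular, it is singular for all $x,y\in R$.

Let $S\subset D$ be the set given by Theorem \ref{hit} for $n=\ell+2$ and $e=1$. Put
\[
I=\{x\in R\ :\ sx\in R\text{ for all }s\in S\}.
\]
This is a right ideal of $R$. It is nonzero, since it contains a common right denominator of the elements of $S$.

Let $x,y\in I$. For every $s\in S$ the matrix
\[
A_0+s(A_1x+A_2y)=W(sx,sy)
\]
is singular. By Theorem \ref{hit}, $W(tx,ty)$ is singular over $D(t)$. Since $1+tx$ and $1+ty$ are nonzero, this means that
\[
w(1+tx,1+ty)=1.
\]
Expanding in $D[[t]]$, we find that all the $w_n$ are identities of $I$. So $I$ is a $PI$-domain.

The ring $I$ is also a right order in $D$. Indeed, let $0\ne a\in I$ and $f\in D$. If $a^{-1}fa=rq^{-1}$ with $r,q\in R$, then $f=(ar)(aq)^{-1}$. By the Posner--Rowen theorem, $D$ is therefore the ring of central fractions of $I$, and it has finite dimension $d^2$ over its centre $C$. The $w_n$ are homogeneous, so they are identities of $D$.

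The field $C$ is infinite, because $D$ is. Hence the $w_n$ are identities of
\[
D\otimes_C\overline C[[t]]\cong M_d(\overline C[[t]]),
\]
where $\overline C$ is the algebraic closure of $C$. Thus the prime radical ring $tM_d(\overline C[[t]])$ belongs to $\mathcal R_w$. By Proposition \ref{domain} it is a domain, so $d=1$.
\end{proof}

Taking $R=D$, we have

\begin{cor}\label{div}
A division ring whose multiplicative group satisfies a nontrivial identity is commutative.
\end{cor}

Proposition \ref{domain}, Lemma \ref{ore} and Proposition \ref{order} together give the counterpart of \cite[Proposition 2.1]{SB}.

\begin{cor}\label{prime}
Every prime ring in $\mathcal R_w$ is a commutative domain.
\end{cor}

We can now characterize the radical rings whose adjoint groups satisfy an identity.

\begin{thm}\label{main}
For a radical ring $R$ the following conditions are equivalent:
\begin{enumerate}
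\item the group $R^\circ$ satisfies a nontrivial identity $w=1$;
\item $R$ satisfies an identity $[x,y]^m=0$;
\item for every $r$ there is an $s$ such that the commutator ideal of each $r$-generated subring of $R$ has zero $s$-th power;
\item for every $r$ there is an $s$ such that the commutator subgroup of each $r$-generated subgroup of $R^\circ$ is nilpotent of class at most $s$.
\end{enumerate}
The number $m$ in {\rm(2)} can be chosen to depend only on $w$. Under these conditions the nilpotent elements of $R$ form an ideal with commutative quotient.
\end{thm}
\begin{proof}
$(1)\Rightarrow(2)$. The intersection of the prime ideals of any ring is a nil ideal. For a ring in $\mathcal R_w$, Corollary \ref{prime} shows that this intersection contains all commutators and all nilpotent elements. This proves the last assertion of the theorem, and shows that every commutator in such a ring is nilpotent.

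Suppose that for each $m$ there are $R_m\in\mathcal R_w$ and $x_m,y_m\in R_m$ with $[x_m,y_m]^m\ne0$. Then the commutator of $(x_m)$ and $(y_m)$ in $\prod_mR_m\in\mathcal R_w$ is not nilpotent, a contradiction. So one value of $m$ serves the whole class $\mathcal R_w$.

\smallskip
$(2)\Rightarrow(3)$. Let $A$ be the free $r$-generated unital ring with the identity $[x,y]^m=0$. The ring of central fractions of a prime image of $A$ satisfies this identity. It is either a matrix ring over a finite field, or it becomes a matrix ring after an extension of its infinite centre, which preserves the identity. Since $[e_{12},e_{21}]$ is not nilpotent, the matrices have size one.

Hence the commutator ideal of $A$ is nil. By Braun's theorem \cite{Br}, the nil radical of a finitely generated $PI$-ring is nilpotent. Every $r$-generated subring of $R$, with a unit adjoined, is an image of $A$, and (3) follows.

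\smallskip
$(3)\Rightarrow(4)$. An $r$-generated subgroup of $R^\circ$ lies in $1+B$ for some $2r$-generated subring $B$. Its commutator subgroup lies in $1+B'$, where $B'$ is the commutator ideal of $B$. If $(B')^s=0$, then $1+B'$ is nilpotent of class at most $s$.

\smallskip
$(4)\Rightarrow(1)$. The two-generated subgroups of $R^\circ$ are solvable of bounded derived length. So any nontrivial word lying deep enough in the derived series of the free group of rank two is an identity of $R^\circ$.
\end{proof}

Finally, we pass to rings with a unit. Let $St_n$ denote the standard polynomial of degree $n$.

\begin{thm}\label{units}
Let $R$ be a semilocal ring, or a unital algebraic algebra over an arbitrary field. Suppose that the group of units of $R$ satisfies the identity $w=1$ of length $\ell$. Then $R$ satisfies the identity
\[
[St_{2\ell}(x_1,\dots,x_{2\ell}),\,St_{2\ell}(y_1,\dots,y_{2\ell})]^m=0,
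\]
where $m$ depends only on $w$.
\end{thm}
\begin{proof}
Suppose first that $GL_n(D)$ satisfies $w=1$ for some division ring $D$. Then $D$ is commutative by Corollary \ref{div}. Moreover $n\le\ell$, since a reduced word of length $\ell$ is not an identity of the symmetric group of degree $\ell+1$.

We claim that every primitive image of $R$ is a ring of matrices of size at most $\ell$ over a field. If $R$ is semilocal, such an image is a simple factor $M_n(D)$ of the quotient by the Jacobson radical. Its units lift to units of $R$, and the claim follows.

Let $R$ be algebraic over $F$. Take a simple $R$-module $V$ with commuting division ring $D$, and a $D$-subspace of $V$ of finite dimension $n$. By the density theorem, the unital subalgebra $R_0$ that stabilizes this subspace maps onto $M_n(D)$.

If the image of $a\in R_0$ is invertible, then its inverse is a polynomial in that image. A surjection of finite dimensional commutative algebras is surjective on units, so the image of $a$ lifts to a unit of $F[a]$. Hence $GL_n(D)$ satisfies $w=1$. Thus $D$ is a field and $\dim_DV\le\ell$, which proves the claim.

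By the Amitsur--Levitzki theorem, all values of $St_{2\ell}$ lie in the Jacobson radical of $R$. This radical belongs to $\mathcal R_w$, and it remains to apply Theorem \ref{main}.
\end{proof}

\section{Open questions}

The proof of Theorem \ref{main} gives no estimate for the exponent $m$.

\begin{question}
Is $m$ bounded by a polynomial in the length of $w$?
\end{question}

\begin{question}
How small can the set $S$ in Theorem \ref{hit} be when the centre is finite? For an infinite centre, $ne+1$ tuples suffice.
\end{question}

The last question returns to the nonassociative setting of \cite{SB}.

\begin{question}
Let $J$ be a quasi-invertible Jordan algebra over a field of characteristic not $2$. Suppose that the group generated by the quadratic operators $U_{1+x}$, $x\in J$, satisfies a nontrivial identity. Does $J$ satisfy an identity $(x,y,z)^m=0$?
\end{question}

\begin{thebibliography}{99}

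\bibitem{AS1} B.~Amberg, Ya.~P.~Sysak, Radical rings with Engel conditions, J. Algebra 231 (2000), 364--373.

\bibitem{AS2} B.~Amberg, Ya.~P.~Sysak, Radical rings with soluble adjoint groups, J. Algebra 247 (2002), 692--702.

\bibitem{Am} S.~A.~Amitsur, Rational identities and applications to algebra and geometry, J. Algebra 3 (1966), 304--359.

\bibitem{BRT} Y.~Billig, D.~Riley, V.~Tasi\'c, Nonmatrix varieties and nil-generated algebras whose units satisfy a group identity, J. Algebra 190 (1997), 241--252.

\bibitem{Br} A.~Braun, The nilpotency of the radical in a finitely generated P.I. ring, J. Algebra 89 (1984), 375--396.

\bibitem{BTK} N.~G.~de Bruijn, C.~van Ebbenhorst Tengbergen, D.~Kruyswijk, On the set of divisors of a number, Nieuw Arch. Wiskunde (2) 23 (1951), 191--193.

\bibitem{Ca} J.~F.~Carlson, The varieties and the cohomology ring of a module, J. Algebra 85 (1983), 104--143.

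\bibitem{Co} P.~M.~Cohn, Skew Fields. Theory of General Division Rings, Cambridge University Press, 1995.

\bibitem{GSV} A.~Giambruno, S.~K.~Sehgal, A.~Valenti, Group algebras whose units satisfy a group identity, Proc. Amer. Math. Soc. 125 (1997), 629--634.

\bibitem{He} I.~N.~Herstein, Topics in Ring Theory, University of Chicago Press, 1969.

\bibitem{Je} S.~A.~Jennings, Radical rings with nilpotent associated groups, Trans. Roy. Soc. Canada, Sect. III, 49 (1955), 31--38.

\bibitem{Liu1} C.-H.~Liu, Group algebras with units satisfying a group identity, Proc. Amer. Math. Soc. 127 (1999), 327--336.

\bibitem{Liu2} C.-H.~Liu, Some properties on rings with units satisfying a group identity, J. Algebra 232 (2000), 226--235.

\bibitem{MY} T.~C.~de Mello, F.~Y.~Yasumura, On nonmatrix varieties of associative rings, arXiv:2603.05635.

\bibitem{MPR} S.~P.~Mishchenko, V.~M.~Petrogradsky, A.~Regev, Characterization of non-matrix varieties of associative algebras, Israel J. Math. 182 (2011), 337--348.

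\bibitem{RW} D.~M.~Riley, M.~C.~Wilson, Associative algebras satisfying a semigroup identity, arXiv:math/9802039.

\bibitem{Ro} L.~H.~Rowen, Polynomial Identities in Ring Theory, Academic Press, 1980.

\bibitem{SB} I.~P.~Shestakov, V.~S.~Bittencourt, Nonmatrix varieties of nonassociative algebras, arXiv preprint, 2022.

\bibitem{Ze} E.~Zelmanov, Lie algebras and torsion groups with identity, arXiv:1604.05678.

\end{thebibliography}

\end{document}
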